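\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\an}{{\rm an}}
\newcommand{\pf}[1]{\medskip\noindent{\em Proof of #1.}}
\newcommand{\QED}{\hfill Q.E.D.\medskip}

\begin{document}

\title[Uniform continuity estimates on singular varieties]
{Uniform continuity estimates on singular varieties: Monge-Amp\`ere equations and the envelope conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A logarithmic modulus of continuity is established for solutions of complex Monge-Amp\`ere equations on every compact normal K\"ahler space. The solution is compared with a finite chain of subsolutions by means of an auxiliary Monge-Amp\`ere equation. In the projective case the estimate stays uniform as the equation degenerates. This proves the continuity of envelopes conjectured by Boucksom and Jonsson, for all unibranch polarized varieties over a trivially valued, algebraically closed field of characteristic zero.
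\end{abstract}

\maketitle

\section{Introduction}

Two problems about plurisubharmonic (psh) functions on singular varieties lie behind this paper. One is to find a modulus of continuity for Monge-Amp\`ere potentials which is valid across the singular set \cite{EGZ, DGZ, GKSS}. The other is the envelope conjecture of S. Boucksom and M. Jonsson \cite[\S5]{BJ}. For an ample line bundle on a unibranch variety, it predicts that the non-Archimedean psh envelope of a continuous function is continuous. The compactness of non-Archimedean psh functions and the solvability of their Monge-Amp\`ere equation depend on it. We show that the first problem has a solution for arbitrary normal singularities (Theorem \ref{thm:kahler}), and that the solution is uniform enough to settle the second in characteristic zero (Theorem \ref{thm:na}).

One step of our proof, Lemma \ref{lem:aux}, is in the spirit of the work of B. Guo and D.H. Phong \cite{GP}, which builds on \cite{GPT}. They compare a solution with a subsolution through an auxiliary Monge-Amp\`ere equation, concentrated where the solution lies below the subsolution. The constants obtained in this way survive degeneration. We apply our lemma to subsolutions made from the solution itself, by taking suprema over small sets.

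\medskip
The setting is the following. Let $X$ be a compact, connected, reduced and locally irreducible complex space of dimension $n$, for example a normal one. Let $\omega$ be a K\"ahler form on $X$, and let $d$ be a distance which is equivalent to the Euclidean one in local embeddings. Fix a K\"ahler resolution $\mu:\tilde X\to X$ and a smooth volume form $dV$ on $\tilde X$, and put $\Vol(E)=\int_{\mu^{-1}E}dV$. By local irreducibility, $\omega$-psh functions on $X$ correspond to $\mu^*\omega$-psh functions on $\tilde X$ \cite{De}. The equation to be studied is
\begin{equation}\label{eqn:main}
(\omega+dd^c\varphi)^n=F\,dV,\qquad \varphi\in PSH(X,\omega)\cap L^\infty(X).
\end{equation}
We normalize $dd^c$ so that the Fubini-Study form is $dd^c\log|z|$. Constants may always depend on the fixed choices of $d$ and $dV$.

When $X$ is smooth and $F\in L\log^pL$ with $p>n$, the solution is continuous \cite{K} and has a logarithmic modulus of continuity \cite{GPTW}. When $X$ is singular and $F\in L^p$ with $p>1$, it is H\"older continuous on compact subsets of the regular part \cite{DD}. Continuity on all of $X$ was proved in special cases in \cite{DZ, CGZ, GGZ}, and in general by Cho and Choi \cite{CC}. Those proofs rest on qualitative approximation or extension theorems, such as that of Forn\ae ss and Narasimhan \cite{FN}, and they give no modulus. The published moduli known to us require more structure. Do and Vu \cite{DV} obtain logarithmic estimates for certain semi-ample classes, and \cite{GKSS, LTZ, GSS} obtain H\"older estimates for log terminal singularities under lower bounds on the Ricci curvature.

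The envelope conjecture is known for smooth varieties in characteristic zero \cite{BFJ, BJ}. That proof uses the subadditivity of multiplier ideals, which fails on singular varieties.

\medskip
We do not try to regularize $\varphi$ near the singular set in one step. We show instead that its oscillation drops by a fixed factor when the scale $r$ is replaced by a fixed power $r^K$. Section 2 does this for K\"ahler spaces. Section 3 treats projective varieties, where the estimate is uniform in the size of $\varphi$. Section 4 passes to the non-Archimedean limit.

\section{The K\"ahler case}

The result of this section imposes no condition on the singularities beyond local irreducibility, and none on the class of $\omega$.

\begin{theorem}\label{thm:kahler}
Let $p>n$, and let $\varphi$ solve \eqref{eqn:main} with $\int F\log^p(e+F)\,dV\le{\mathcal N}$. There are $C,\gamma>0$, depending only on $X,\omega,p,{\mathcal N}$, such that
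$$|\varphi(x)-\varphi(y)|\le C\,|\log d(x,y)|^{-\gamma}\qquad\text{whenever } d(x,y)\le 1/2 .$$
\end{theorem}

Four lemmas prepare the proof. We use the following $L^\infty$ estimate \cite{K, EGZ, DPa, GPT}. If $q>n$, $g\ge0$, $\int g\,dV=\int\omega^n$ and $\int g\log^q(e+g)\,dV\le{\mathcal N}$, then $(\omega+dd^c\psi)^n=g\,dV$ has a bounded solution. It is unique up to a constant, and its oscillation is at most $C(X,\omega,q,{\mathcal N})$.

The first lemma is the comparison by an auxiliary equation. We give it in a one-step form suited to weak solutions, using a device from the stability estimates of \cite{GLZ}.

\begin{lemma}\label{lem:aux}
Let $\lambda\ge1$, let $\varphi$ solve \eqref{eqn:main}, and let $v\in PSH(X,\omega)$. Assume $|\varphi|,|v|\le\lambda$ and $\Vol\{v>\varphi\}\le e^{-T}$.

{\rm (1)} Under the hypothesis of Theorem \ref{thm:kahler}, there is $\beta_0=\beta_0(n,p)>0$ such that $v\le\varphi+C\lambda T^{-\beta_0}$ for $T\ge C$.

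{\rm (2)} If $\|F\|_{L^2}\le e^\lambda$, then $v\le\varphi+C\lambda e^{-T/(12n)}$ for $T\ge C\lambda$, where $C=C(X,\omega)$.
\end{lemma}

\pf{Lemma \ref{lem:aux}} Fix $q>n$, with $q<p$ in case (1). Put $E=\{v>\varphi\}$ and $g=\alpha^{-n}F{\mathbf 1}_E$, where $\alpha^n=T^{-(p-q)/2}$ in case (1) and $\alpha^n=e^{-T/12}$ in case (2). Then
$$\int g\log^q(e+g)\,dV\le1 .$$
In case (1), this follows from $\int_EF\log^q(e+F)\,dV\le CT^{q-p}$, which is seen by splitting $E$ at $F=e^{T/2}$. In case (2), it follows from $g\log^q(e+g)\le C(g+g^{3/2})$ and H\"older's inequality.

Let $b=\min(1,\int\omega^n)$, and solve the auxiliary equation
$$(\omega+dd^c\psi)^n=(bg+c)\,dV,\qquad \sup\psi=0,$$
where the constant $c\ge0$ adjusts the total mass. We have $\psi\ge-C_1$. Put $\varepsilon=(2/b)^{1/n}\alpha$. If $\varepsilon\ge1$ there is nothing to prove, so assume $\varepsilon<1$. The function
$$\Psi=(1-\varepsilon)v+\varepsilon\psi-\varepsilon\lambda$$
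is $\omega$-psh and $\Psi\le v$. On $\{\Psi>\varphi\}\subset E$ we have $(\omega+dd^c\Psi)^n\ge2F\,dV$. By the comparison principle, $F\,dV$ has no mass on this set. By the domination principle, $\Psi\le\varphi$ (see \cite{BEGZ} for both principles). Thus $v\le\varphi+\varepsilon(2\lambda+C_1)$. \QED

The subsolutions will be built from branched coverings. By a {\em chart} we mean a finite surjective map $\pi:U\to V$, of degree $\nu$, together with a form $\theta$, of one of two types.

\smallskip
(a) $U\subset X$ is open and embedded in a domain of $\C^N$, the map $\pi$ is a linear projection onto a ball $V\subset\C^n$, and $\theta=0$.

(b) $U=X\subset\PP^N$, the map $\pi$ is a linear projection onto $V=\PP^n$, the form $\theta$ is the pull-back of the Fubini-Study form, and $d$ is the Fubini-Study distance. Here $\pi$, $\theta$ and $d$ are also defined near $X$ in $\PP^N$.

\smallskip
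Type (b) will serve in Section 3. We write $d$ also for the standard distance on $V$. Let $Z_j\subset U$ be the analytic set where the local degree of $\pi$ is at least $j$, so that
$$U=Z_1\supset Z_2\supset\dots\supset Z_{\nu+1}=\emptyset .$$
Put $\delta_j=\min(1,d(\cdot,Z_j))$. Taking the logarithm of a system of equations for $Z_j$ gives a $\theta$-psh function $\psi_j\le0$, for $j\ge 2$. In type (a) we shrink $U$ for this purpose. If $Z_j=\emptyset$, then $\delta_j=1$ and we take $\psi_j=0$.

From now on, points stay in a small neighbourhood of a fixed compact subset of $U$. There are $A\ge2$ and $T_*$ such that the following hold for all $T\ge T_*$.

\begin{enumerate}
\item[(L1)] If $y\in U$ and $d(\pi y,\zeta)\le e^{-AT}$, then $d(y,\pi^{-1}\zeta)\le e^{-T}$. A connected subset of $U$ whose image has diameter at most $e^{-AT}$ has diameter at most $e^{-T}$.
\item[(L2)] If $z\in Z_j$ and $\delta_{j+1}(z)\ge e^{-T}$, then the other points of the fibre through $z$ are at distance at least $e^{-AT}$ from $z$.
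\item[(L3)] Two points of $U$ at distance at most $e^{-AT}$ are joined by a path in $U$ whose image under $\pi$ has diameter at most $e^{-T}$.
\item[(L4)] If $\delta_j\le e^{-AT}$ then $\psi_j\le-T$. If $\delta_j\ge e^{-T}$ then $\psi_j\ge-AT$.
\item[(L5)] $\Vol\{\delta_2\le e^{-AT}\}\le e^{-T}$. Also $\Vol(E)\le e^{-T}$ whenever $\pi(E)$ has volume at most $e^{-AT}$.
\end{enumerate}

These are instances of the \L ojasiewicz inequality and of the Whitney regularity of closed subanalytic sets \cite[\S6]{BM}. For (L1), note that $\pi$ is open and its fibres have at most $\nu$ points. For (L2), note that a point of $Z_j$ can collide with another point of its fibre only on $Z_{j+1}$. For (L5), use that small negative powers of nonzero holomorphic functions are locally integrable on $\tilde X$. In type (b), (L4) holds at nearby points of $\PP^N$ as well. We enlarge $T_*$ whenever convenient.

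For a bounded $\theta$-psh function $u$ on $U$, set
$$M(y,T)=\sup\{u(y'):\ y'\in U,\ d(y,y')\le e^{-T}\}.$$
This need not be $\theta$-psh in $y$. The next lemma gives a substitute in a tube around each $Z_j$.

\begin{lemma}\label{lem:tube}
Let $S\ge T_*$, $T=8A^2S$ and $0\le r\le e^{-T}$. The function
$$w(y)=\sup\{u(y'):\ y'\in U,\ d(y,y')\le e^{-3AS},\ d(\pi y,\pi y')\le r\}$$
is $\theta$-psh on
$$G_j(S)=\{\delta_j<e^{-T},\ \delta_{j+1}>e^{-S}\}.$$
In type (b), it is $\theta$-psh on the open subset of $\PP^N$ given by the same inequalities.

If $j=1$ and $y\in G_1(S)\cap U$, then $\pi$ has an inverse through $y$ over the ball $B(\pi y,2e^{-T})$, and $w(y)$ is the supremum of $u\circ\pi^{-1}$ on $\bar B(\pi y,r)$.
\end{lemma}

\pf{Lemma \ref{lem:tube}} Let $y\in G_j(S)$, and choose $z\in Z_j$ with $d(y,z)<e^{-T}$. Then $\delta_{j+1}(z)\ge e^{-2S}$. By (L2), the other points of the fibre through $z$ are at distance at least $e^{-2AS}$ from $z$.

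Let $B=B(\pi y,2e^{-T})$. By (L1), every $y'\in U$ over $B$ lies within $e^{-T/(2A)}=e^{-4AS}$ of that fibre. Hence
$$d(y,y')\le2e^{-4AS}\qquad\text{or}\qquad d(y,y')\ge\tfrac12e^{-2AS}.$$
The points of the first kind form an open and closed subset $N$ of $U\cap\pi^{-1}B$. It is nonempty, by (L1) applied to $z$. So $N\to B$ is a branched covering, and
$$\hat u(\zeta)=\max\{u(y'):\ y'\in N,\ \pi y'=\zeta\}$$
is psh on $B$ in type (a), and psh with respect to the Fubini-Study form in type (b).

For $y_1$ near $y$, the value $w(y_1)$ is the supremum of $\hat u$ on $\bar B(\pi y_1,r)$. This is the supremum of $\hat u(g\pi y_1)$ over the compact family of translations, or unitary transformations, $g$ which move no point by more than $r$. It is therefore $\theta$-psh. If $j=1$ and $y\in U$, we take $z=y$, and then $N\to B$ has degree one. \QED

Local irreducibility enters through the following three-ball inequality. It may be viewed as a version of Izumi's theorem \cite{Iz} for psh functions, uniform in the centre.

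\begin{lemma}\label{lem:three}
There is $C_0\ge1$, depending only on the chart, with the following property. For each $K\ge1$ there are $\kappa\in(0,1)$ and $T_K$ such that, for all $u$, $y$ and $T\ge T_K$,
$$M(y,C_0T)\le\kappa M(y,KT)+(1-\kappa)M(y,T)+e^{-T}.$$
\end{lemma}

\pf{Lemma \ref{lem:three}} In type (b), we add to $u$ a local potential of $\theta$ which is $O(e^{-2T})$ on $B(y,e^{-T})$. This accounts for the last term. It remains to prove the following. If $v\le0$ is bounded and psh on $B(y,e^{-T})$, and $v\le-1$ on $B(y,e^{-KT})$, then $v\le-\kappa$ on $\bar B(y,e^{-C_0T})$.

\smallskip
{\em Step 1: a polydisc.} We work in one of finitely many coordinate patches $(\zeta',\zeta_n)$ of $V$. In it, $\pi$ is unramified outside the zero set $\Sigma$ of a Weierstrass polynomial in $\zeta_n$, of degree $s$, with discriminant $\Delta(\zeta')\not\equiv0$. Translate so that $\pi y=0$. One of the $s+1$ annuli
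$$e^{-(2A+3i+3)T}<|\zeta_n|\le e^{-(2A+3i)T},\qquad 0\le i\le s,$$
contains no root over $\zeta'=0$. For this $i$, put $R=e^{-(2A+3i+1)T}$ and $R_1=e^{-T}R$. The roots are H\"older continuous in $\zeta'$. So there is a fixed $C_1\ge2A+3s+2$ such that, for $|\zeta'|<R':=e^{-C_1T}$, every root has modulus at most $R_1/10$ or at least $2R$.

Let $P=\{|\zeta'|<R',\ |\zeta_n|<R\}$, and let $N$ be the component of $\pi^{-1}P$ in $U$ containing $y$. By (L1), $N\subset B(y,e^{-T})$. Put $C_0=A(C_1+2)$. By (L3), the ball $\bar B(y,e^{-C_0T})$ lies in $N$ and projects into
$$P_1=\{|\zeta'|\le e^{-T}R',\ |\zeta_n|\le R_1\}.$$
Let $\hat v\le0$ be the psh function on $P$ obtained by maximizing $v$ over the fibres of $N$. It suffices to show that $\hat v\le-\kappa$ on $P_1$.

\smallskip
{\em Step 2: connected slices.} Since $N$ is connected and locally irreducible, $N\setminus\pi^{-1}\Sigma$ is a connected covering of $P\setminus\Sigma$. Its restriction to a slice $\{\zeta'={\rm const}\}$ with $\Delta(\zeta')\ne0$ is also connected, by Zariski's classical argument. Namely, over $\{\Delta\ne0\}$ the set $P\setminus\Sigma$ is a fibre bundle with the section $\zeta_n=R/2$. The fundamental group of this bundle is generated by loops in a fibre and loops in the section, and it surjects onto that of $P\setminus\Sigma$. Loops in the section are contractible in $P\setminus\Sigma$.

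Choose $r_1=e^{-k_1T}$ with $k_1=2AK+C_1+2$. Let $N_1\subset N$ be the component through $y$ of the preimage of $\{|\zeta'|,|\zeta_n|<r_1\}$. By (L1), $v\le-1$ on $N_1$.

The vanishing order of $\Delta$ is bounded, so $\sup_{|\zeta'|<r_1/2}|\Delta|\ge r_1^{C}$. Hence there are $k_2=k_2(K)$ and a ball $B''\subset\{|\zeta'|<r_1\}$ of radius $\varrho=e^{-k_2T}\le r_1/10$, over which the roots are more than $4\varrho$ apart.

\smallskip
{\em Step 3: an estimate on one slice.} Fix $\zeta'\in B''$. Let $\Gamma$ be the connected Riemann surface over $\{|\zeta_n|<R\}$ obtained by filling in the punctures of the slice. On $\Gamma$, the function $v$ is bounded, subharmonic and negative. As in Moser's proof of the Harnack inequality, $h=\log(-v)$ satisfies
$$\int_\Gamma\chi^2|\nabla h|^2\le4\int_\Gamma|\nabla\chi|^2$$
for Lipschitz $\chi$ with compact support. Taking $\chi$ linear in $\log|\zeta_n|$ between $2R_1$ and $R/2$ gives
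\begin{equation}\label{eqn:energy}
\int_{\Gamma\cap\{|\zeta_n|<2R_1\}}|\nabla h|^2\le \frac CT .
\end{equation}

Let $W$ be the disc $\{|\zeta_n|\le R_1\}$ with the $\varrho$-discs about the roots removed. Its preimage in $\Gamma$ is connected. Let $\ell(\zeta_n)$ be the smaller of $|\zeta_n|+\varrho$ and the distance from $\zeta_n$ to the roots. Cover $W$ by Whitney discs $Q=D(\zeta_n,\ell(\zeta_n)/20)$ centred in $W$, such that the discs $10Q$ have bounded overlap. There are boundedly many of them in each dyadic annulus about the origin or a root, hence at most $Ck_2T$ in all. Each $10Q$ lifts to $\Gamma$ without ramification.

One disc $Q$ lies in $\{|\zeta_n|<3\varrho\}$, so it has a lift in $N_1$, and there $h\ge0$. By the Poincar\'e inequality, the means of $h$ on two intersecting lifted discs differ by at most $C\|\nabla h\|_{L^2(10Q)}$. Sum this along a chain without repetitions, and use the Cauchy-Schwarz inequality and \eqref{eqn:energy}. The mean of $h$ on every lifted disc is then at least
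$$-C(k_2T)^{1/2}\,T^{-1/2}=-C\sqrt{k_2}.$$
By Jensen's inequality and the sub-mean value property, $v\le-\kappa_1:=-\frac14e^{-C\sqrt{k_2}}$ on every lifted disc. In particular $\hat v(\zeta',\cdot)\le-\kappa_1$ on the circle $|\zeta_n|=R_1$, and hence inside it.

\smallskip
{\em Step 4: the other variables.} Fix $|\zeta_n|\le R_1$. Apply the three-circles theorem to $\hat v(\cdot,\zeta_n)$ about the centre of $B''$, with radii $\varrho$, $2e^{-T}R'$ and $R'/2$. This gives $\hat v\le-\kappa_1/(2k_2)$ on $P_1$. When $n=1$ there is no variable $\zeta'$, and this step is omitted. \QED

We can now carry a definite gain from the unramified set down to the deepest $Z_j$.

\begin{lemma}\label{lem:gain}
Fix a chart and an open set $U'\Subset U$, with $U'=X$ in type (b). There are $K\ge2$, $\kappa\in(0,1)$ and $T_*$ with the following property. Let $u$ be $\theta$-psh on $U$ with $|u|\le\lambda$, where $\lambda\ge1$. Let $H$ be a function on $U'$, and let
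$$T_0\ge T_*,\qquad \kappa^{-1}e^{-T_0}\le\tau\le\lambda\le T_0 .$$
Assume:

{\rm (i)} $M(\cdot,T_0)\le H$ and $u\le H-\tau$ on $U'$, and $M(\cdot,T_0)\le H-\tau$ outside a compact subset of $U'$;

{\rm (ii)} if $v\le2\lambda$ is $\theta$-psh on an open set $G\subset U'$, with $\{v>H\}\Subset G$ and $\Vol\{v>H\}\le e^{-T_0}$, then $v\le H+\kappa\tau$ on $G$.

\noindent Then $M(\cdot,KT_0)\le H-\kappa\tau$ on $U'$.
\end{lemma}

\pf{Lemma \ref{lem:gain}} We prove the following statement by induction on $j=1,\dots,\nu$.

\smallskip
$({\rm P}_j)$ {\em For each $k\ge1$ there are $k'\ge1$ and $\kappa'\in(0,1)$ such that
$$M(y,k'T_0)\le H(y)-\kappa'\tau\qquad\text{for } y\in U' \text{ with } \delta_{j+1}(y)\ge e^{-kT_0},$$
provided $\kappa$ is small and $T_*$ is large. All four constants depend only on $j$, $k$, the chart and $U'$.}

\smallskip
Since $\delta_{\nu+1}=1$, the lemma follows from $({\rm P}_\nu)$ with $k=1$.

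Fix $j$ and $k$. Put
$$S=(C_0+8A^2)kT_0,\qquad T=8A^2S,\qquad G=G_j(S)\cap U'.$$
Let $w$ be the function of Lemma \ref{lem:tube} with $r=e^{-3T}$. On $G$ we have
\begin{equation}\label{eqn:w}
M(\cdot,3AT)\le w\le M(\cdot,C_0T_0)\le H .
\end{equation}
For a number $\sigma\in(0,\frac12]$ to be chosen, define the $\theta$-psh function
$$v=(1-\varepsilon)w+\varepsilon\psi_{j+1}+\frac{\sigma\tau}2,\qquad \varepsilon=\frac{\sigma\tau}{4AkT_0}.$$
Since $\varepsilon\lambda\le\sigma\tau/8$,
\begin{equation}\label{eqn:v}
w+\varepsilon\psi_{j+1}+\tfrac38\sigma\tau\le v\le w+\varepsilon\psi_{j+1}+\sigma\tau\le2\lambda .
\end{equation}
We check that (ii) applies to $v$. By (i), $v\le H$ outside a compact subset of $U'$. Where $\delta_{j+1}\le e^{-S/2}$, property (L4) gives $\varepsilon\psi_{j+1}\le-\varepsilon S/(2A)\le-\sigma\tau$, so $v\le H$ there too.

\smallskip
{\em The case $j=1$.} Take $\sigma=1/2$. What we have just said shows that $\{v>H\}\Subset G$. By (i), this set lies in $\{w>u+\tau/2\}$.

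For a subharmonic function $g$ with $|g|\le\lambda$ on a ball $B_{4\rho}\subset\C^n$, and $r\le s\le\rho$, we have
$$\sup_{B(\zeta,r)}g\le g_s(\zeta)+C\lambda\frac rs,\qquad \int_{B_\rho}(g_s-g)\le C\lambda\frac s\rho\,\rho^{2n}.$$
Here $g_s(\zeta)$ is the mean over $B(\zeta,s)$, and $\zeta\in B_\rho$. The first bound is the sub-mean value property, and the second is Fubini's theorem. Apply these to the branches of $u\circ\pi^{-1}$, after adding a smooth potential in type (b). Take $\rho$ a small fixed multiple of $e^{-T}$ and $s=\sqrt{r\rho}$, and sum over a cover with bounded overlap. The integral of $w-u\ge0$ over $G$, for the volume pulled back from $V$, is then at most $C\lambda e^{-T}$.

So $\pi\{v>H\}$ has volume at most $C\lambda e^{-T}/\tau\le e^{-AT_0}$. By (L5), $\Vol\{v>H\}\le e^{-T_0}$.

\smallskip
{\em The case $j\ge2$.} Now $\Vol(G)\le e^{-T_0}$ by (L5), and we must control the outer boundary of the tube. Apply $({\rm P}_{j-1})$ with $2T/T_0$ in place of $k$. This ratio does not depend on $T_0$. We obtain $k_1,\kappa_1$ such that
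\begin{equation}\label{eqn:ind}
M(y,k_1T_0)\le H(y)-\kappa_1\tau\qquad\text{if }\delta_j(y)\ge e^{-2T}.
\end{equation}
Let $\kappa_2$ be the constant of Lemma \ref{lem:three} for $K=k_1$. At points of $G$ with $\delta_j\ge e^{-2T}$,
$$w\le\kappa_2M(\cdot,k_1T_0)+(1-\kappa_2)M(\cdot,T_0)+e^{-T_0}\le H-(\kappa_1\kappa_2-\kappa)\tau .$$
Take $\sigma=\kappa_1\kappa_2/2$. If $\kappa\le\sigma$, then $v\le H$ at these points, and so $\{v>H\}\Subset G$.

\smallskip
In both cases, (ii) gives $v\le H+\kappa\tau$ on $G$. Let $y\in U'$ satisfy $\delta_{j+1}(y)\ge e^{-kT_0}$. Then $\varepsilon\psi_{j+1}(y)\ge-\sigma\tau/4$ by (L4). If $y\in G$ and $\kappa\le\sigma/16$, then \eqref{eqn:w} and \eqref{eqn:v} give
$$M(y,3AT)\le H(y)-\sigma\tau/16 .$$
If $y\notin G$, then $j\ge2$ and $\delta_j(y)\ge e^{-T}$, so \eqref{eqn:ind} applies. This proves $({\rm P}_j)$. \QED

\pf{Theorem \ref{thm:kahler}} Normalize so that $-C_2\le\varphi\le0$, and put $B=C_2+1$. To localize, we weight $\varphi$ by a factor slightly larger than one, as in the continuity arguments of \cite{K, DZ, CC}. For $0\le\eta\le1$, let
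$$\Omega_\eta(T)=\sup\{\varphi(y')-(1+\eta)\varphi(y):\ d(y,y')\le e^{-T}\}.$$
This is nonincreasing in $T$, and $\Omega_0\le\Omega_\eta\le\Omega_0+B\eta$. We claim that there are $K,C_3,c>0$ such that, for $0<\eta\le1$,
\begin{equation}\label{eqn:step}
T\ge C_3\eta^{-1/\beta_0},\quad\Omega_\eta(T)\ge B\eta\quad\Longrightarrow\quad\Omega_\eta(KT)\le\Omega_\eta(T)-c\eta .
\end{equation}

Choose finitely many small charts of type (a), and sets $U''\Subset U'\Subset U$ such that the $U''$ cover $X$. Take $K,\kappa,T_*$ from Lemma \ref{lem:gain}, common to these charts. Let $x\in U''$. Subtracting the real part of the Levi polynomial at $x$ from a potential of $\omega$ gives a potential $\rho\ge0$ on $U$ with $\rho(x)=0$. It satisfies $\rho\ge c_0$ near $\partial U'$. Both $c_0\in(0,1)$ and the Lipschitz constant $L$ of $\rho$ can be taken independent of $x$. Put
$$u=\rho+\varphi,\qquad a=\Omega_\eta(T)+Le^{-T},\qquad H=(1+\eta)u+a,\qquad\tau=c_0\eta .$$
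We apply Lemma \ref{lem:gain} with $T_0=T$ and a fixed $\lambda$.

The definition of $\Omega_\eta$ gives $M(\cdot,T)\le H-\eta\rho$. Also $H-u=\eta u+a\ge\eta$. So (i) holds.

Let $v$ and $G$ be as in (ii). The function equal to
$$\max\Big(\frac{v-a}{1+\eta},\,u\Big)-\rho$$
on $G$, and to $\varphi$ elsewhere, is $\omega$-psh and uniformly bounded. It exceeds $\varphi$ exactly on $\{v>H\}$. Lemma \ref{lem:aux}(1) gives $v\le H+CT^{-\beta_0}$. For $C_3$ large, this proves (ii), and the numerical conditions of Lemma \ref{lem:gain} hold as well.

Evaluate the conclusion of that lemma at $x$, using $\rho\ge0=\rho(x)$. For $d(x,y')\le e^{-KT}$ we obtain
$$\varphi(y')-(1+\eta)\varphi(x)\le\Omega_\eta(T)+Le^{-T}-\kappa c_0\eta .$$
This proves \eqref{eqn:step} with $c=\kappa c_0/2$.

Let $J=\lceil2B/c\rceil$. If $T\ge C_3\eta^{-1/\beta_0}$ and $\Omega_0(T)\le2B\eta$, then $\Omega_\eta(T)\le3B\eta$. At most $J$ applications of \eqref{eqn:step} give $\Omega_0(K^JT)\le B\eta$. Put $K_1=\max(K^J,2^{1/\beta_0})$ and take $\eta=2^{-i}$. By induction,
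$$\Omega_0(C_3K_1^{i+1})\le B\,2^{-i},\qquad i\ge0 .$$
The theorem follows, with $\gamma=\log2/\log K_1$. \QED

\noindent{\bf Remark 2.1.} Under an entropy bound, the logarithmic form of the modulus cannot be improved, even for smooth $X$. The function $|\log|z_1||^{-b}+|z|^2$ has density in $L\log^pL$ near the origin as soon as $b>p-1$. We do not determine the best $\gamma$, and we do not address H\"older continuity for $F\in L^p$. Local irreducibility cannot be dropped: on a nodal curve, a solution on the normalization generally takes two different values over the node.

\section{The projective case}

Let now $X\subset\PP^N$, and let $\omega$ be the Fubini-Study form. A single chart of type (b) covers $X$, so no localization is needed. This allows both $\varphi$ and $F$ to become large. Near $X$ we have $\omega=\theta+dd^c\phi_0$ for a smooth function $\phi_0$. Thus $\varphi$ is $\omega$-psh exactly when $u=\varphi+\phi_0$ is $\theta$-psh. In this section, constants depend only on $X\subset\PP^N$.

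\begin{theorem}\label{thm:proj}
There are $C,\gamma>0$ with the following property. If $\lambda\ge1$ and $\varphi$ solves \eqref{eqn:main} with $|\varphi|\le\lambda$ and $\|F\|_{L^2}\le e^\lambda$, then for $T>0$,
$$|\varphi(x)-\varphi(y)|\le C\lambda\Big(\frac\lambda T\Big)^\gamma\qquad\text{whenever }d(x,y)\le e^{-T}.$$
\end{theorem}

\pf{Theorem \ref{thm:proj}} After multiplying $\lambda$ by a constant, we have $|u|\le\lambda/2$. Let $\Omega(T)=\sup_X(M(\cdot,T)-u)\le\lambda$. For $T\ge C_1\lambda$, we claim that
\begin{equation}\label{eqn:contract}
\Omega(KT)\le\max\big((1-\kappa)\Omega(T),\ C_2\lambda e^{-T/(12n)}\big).
\end{equation}
We may assume that $\Omega(T)$ exceeds the second term. Apply Lemma \ref{lem:gain} with $T_0=T$, $\tau=\Omega(T)$ and $H=u+\tau$. Condition (i) is immediate. For (ii), extend $\max(v-\tau,u)$ by $u$ outside $G$, subtract $\phi_0$, and use Lemma \ref{lem:aux}(2). This proves \eqref{eqn:contract}.

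By induction, $\Omega(K^iC_1\lambda)\le C\lambda(1-\kappa)^i$. Since $\phi_0$ is Lipschitz, the theorem follows. \QED

The uniformity in $\lambda$ lets us approximate envelopes by polynomials whose degree does not depend on $\lambda$. For a form $s$ of degree $m$, write $|s|=|s(z)|/|z|^m$. For a smooth function $h$ on $X$, put
\begin{align*}
P(h)&=\sup\{v\in PSH(X,\omega):\ v\le h\},\\
P_m(h)&=\sup\{\tfrac1m\log|s|:\ \deg s=m,\ |s|\le e^{mh}\text{ on }X\}.
\end{align*}

\begin{theorem}\label{thm:sections}
There are $C>0$ and $\beta\in(0,1)$ with the following property. If $\lambda\ge1$, $|h|\le\lambda$ and $-e^\lambda\omega\le dd^ch\le e^\lambda\omega$, then for all $m\ge1$,
$$P(h)-C\lambda m^{-\beta}\le P_m(h)\le P(h)\qquad\text{on }X.$$
\end{theorem}

We first extend $P(h)$ to the ambient space, up to a small error. The pieces are glued with logarithmic barriers, in the manner of Demailly and P\u aun \cite{DP}.

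\begin{lemma}\label{lem:ext}
Let $\lambda\ge1$ and $e^{-T_0}\le\varepsilon\le\lambda\le T_0$. Let $\varphi\in PSH(X,\omega)$ satisfy $|\varphi|\le\lambda$, and $|\varphi(x)-\varphi(y)|\le\varepsilon$ whenever $d(x,y)\le e^{-T_0}$. Then there is a bounded $\Phi\in PSH(\PP^N,\omega)$ such that
$$|\Phi(y)-\varphi(x)|\le C\varepsilon\qquad\text{for }x\in X,\ y\in\PP^N,\ d(x,y)\le e^{-CT_0}.$$
\end{lemma}

\pf{Lemma \ref{lem:ext}} After multiplying $\varepsilon$, $\lambda$ and $T_0$ by constants, the hypotheses hold for $u=\varphi+\phi_0$, and $T_0\ge T_*$. Define, for $j=\nu,\dots,1$,
$$T_{\nu+1}=T_0,\qquad S_j=24(\nu+1)A^2\,T_{j+1},\qquad T_j=8A^2S_j .$$
Let $w_j$ be the function of Lemma \ref{lem:tube} with $r=0$, on the set $G_j=G_j(S_j)\subset\PP^N$. Put
$$v_j=(1-\varepsilon_j)w_j+\varepsilon_j\psi_{j+1}-6j\varepsilon,\qquad\varepsilon_j=\frac{\varepsilon}{2AT_{j+1}} .$$
Let $W=\{y\in\PP^N:\delta_1(y)<e^{-2T_1}\}$. For $y\in W$, let $\bar u(y)$ be the value of $u$ at a nearest point of $X$. On $W\cap G_j$ we have $|w_j-\bar u|\le\varepsilon$, and hence
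\begin{equation}\label{eqn:vj}
|v_j-(\bar u+\varepsilon_j\psi_{j+1}-6j\varepsilon)|\le2\varepsilon .
\end{equation}

Given $y\in W$, let $i$ be the least index with $\delta_{i+1}(y)\ge e^{-2T_{i+1}}$. Then $y\in G_i$. By (L4) and \eqref{eqn:vj},
$$v_i(y)\ge\bar u(y)-(6i+3)\varepsilon .$$
Suppose that $y$ also lies in $G_j$, close to its boundary. There are two possibilities.

If $\delta_j(y)\ge e^{-2T_j}$, then $i<j$, and $v_j(y)\le\bar u(y)-(6j-2)\varepsilon<v_i(y)$.

If $\delta_{j+1}(y)\le e^{-S_j/2}$, then $\varepsilon_j\psi_{j+1}(y)\le-6(\nu+1)\varepsilon$ by (L4), and again $v_j(y)<v_i(y)$.

Therefore $v(y)=\max\{v_j(y):y\in G_j\}$ is $\theta$-psh on $W$, and $|v-\bar u|\le C\varepsilon$. In particular $v-\phi_0$ is $\omega$-psh, with $|v-\phi_0|\le C_1\lambda$.

Equations for $X$ give an $\omega$-psh function $\psi\le0$ on $\PP^N$. We may assume $A$ was chosen so that $\psi$ satisfies (L4) with $\delta_1$. The function
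$$v_0=\frac\lambda{T_1}\psi+(3A+C_1)\lambda$$
is $\omega$-psh. It is at least $C_1\lambda$ where $\delta_1\ge e^{-3T_1}$, and at most $-C_1\lambda$ where $\delta_1\le e^{-CT_1}$. Take $\Phi=\max(v-\phi_0,v_0)$ on $W$, and $\Phi=v_0$ elsewhere. \QED

\pf{Theorem \ref{thm:sections}} The upper bound is clear. Put $\varphi=P(h)$, so that $|\varphi|\le\lambda$. By \cite{Be}, applied on $\tilde X$,
$$(\omega+dd^c\varphi)^n\le{\mathbf 1}_{\{\varphi=h\}}(\omega+dd^ch)^n\le Ce^{n\lambda}dV .$$
So Theorem \ref{thm:proj} applies to $\varphi$, with $\lambda$ multiplied by a constant. Put
$$\beta=\frac\gamma{1+\gamma},\qquad T_0=\lambda m^{1-\beta},\qquad\varepsilon=C\lambda m^{-\beta}.$$
Since $P_m(h)\ge-\lambda$, we may assume $\varepsilon\le\lambda$. The hypotheses of Lemma \ref{lem:ext} then hold. Let $\Phi$ be the resulting function.

We use the Ohsawa-Takegoshi theorem in the following form \cite{Oh}. For every psh function $\Psi$ on $\C^N$, there is an entire function $s$ with $s(0)=1$ and
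$$\int_{\C^N}|s|^2e^{-\Psi}(1+|z|^2)^{-N-1}\le C_Ne^{-\Psi(0)}.$$
Apply it to $\Psi=2m\Phi+m\log(1+|z|^2)$, in unitary affine coordinates centred at a point $x\in X$. As $\Phi$ is bounded, $s$ is a polynomial of degree at most $m$. After rescaling, we obtain a form $s$ of degree $m$ with
$$|s|(x)=e^{m\Phi(x)},\qquad\int_{\PP^N}|s|^2e^{-2m\Phi}\omega^N\le C .$$
The sub-mean value inequality on balls of radius $r=e^{-CT_0}$ gives, on $X$,
$$\frac1m\log|s|\le\varphi+C\varepsilon+Cr^2+\frac{CT_0}m\le h+C'\varepsilon .$$
Thus $e^{-C'm\varepsilon}s$ is admissible for $P_m(h)$, and $P_m(h)(x)\ge\varphi(x)-C''\varepsilon$. \QED

\section{Non-Archimedean envelopes}

Let $X$ be a projective variety over an algebraically closed field $k$ with the trivial absolute value, and let $L$ be an ample line bundle. The Berkovich space $X^\an$ is the compact space of semivaluations $v$ on $X$. A section $s$ of $mL$ defines the function $\log|s|(v)=-v(s)$ on it. The following notions are those of \cite{BJ}.

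\begin{definition}
A Fubini-Study function of degree $m$ is a function on $X^\an$ of the form
\begin{equation}\label{eqn:FS}
\varphi=\frac1m\max_i\big(\log|s_i|+a_i\big),
\end{equation}
where $a_i\in{\mathbb Z}$ and the finitely many $s_i\in H^0(X,mL)$ have no common zero. A PL function is a rational linear combination of such functions. An $L$-psh function is the limit, not identically $-\infty$, of a decreasing net of Fubini-Study functions. The envelope $P_L(f)$ of $f\in C^0(X^\an)$ is the supremum of the $L$-psh functions below $f$.
\end{definition}

PL functions are dense in $C^0(X^\an)$, and valuations of the function field are dense in $X^\an$ \cite[\S2]{BJ}. By Dini's lemma, $P_L(f)$ is also the supremum of the Fubini-Study functions below $f$.

\begin{theorem}\label{thm:na}
Assume that $k$ has characteristic zero and that $X$ is unibranch. Then $P_L(f)$ is continuous for every $f\in C^0(X^\an)$.

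If $f$ is PL, there are $C,\beta>0$ and, for all sufficiently divisible $m$, Fubini-Study functions $\varphi^m$ of degree $m$ such that
$$\varphi^m\le P_L(f)\le\varphi^m+Cm^{-\beta}\qquad\text{on }X^\an .$$
\end{theorem}

\pf{Theorem \ref{thm:na}} The operator $P_L$ does not increase uniform distances, so it suffices to prove the second assertion. Assume first that $k=\C$. Then $X$ is locally irreducible as a complex space. Replacing $L$ by a multiple, we may assume that $L={\mathcal O}(1)$ for an embedding in which every section of every $mL$ is the restriction of a form.

\smallskip
{\em Step 1: complex approximants.} We recall the standard dictionary between PL functions and test configurations \cite{BHJ, BJ}. To the function \eqref{eqn:FS} we attach the smooth $\omega$-psh functions
$$\varphi_t=\frac1{2m}\log\sum_i|t|^{-2a_i}|s_i|^2\qquad\text{on }X,\qquad 0<|t|\le e^{-1}.$$
To a PL function $f$ we attach the corresponding linear combination $f_t$.

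Let ${\mathcal X}\to X\times\C$ be a $\C^*$-equivariant log resolution of $(t)$ and of the fractional ideals $\sum_it^{-a_i}(s_i)$ which occur in $f$. Write its central fibre as $\sum b_EE$. There is a ${\mathbb Q}$-divisor $D=\sum d_EE$ such that, in terms of local equations $z_E$,
$$f_t=-\sum_Ed_E\log|z_E|+O(1).$$
For a valuation $v$ of $\C(X)$, the number $f(v)$ is the value on $D$ of the $\C^*$-invariant extension of $v$ with $v(t)=1$. Each $b_E^{-1}{\rm ord}_E$ is such an extension. Hence
\begin{equation}\label{eqn:dict}
f\ge0\text{ on }X^\an\iff D\ge0\iff f_t\text{ is bounded below uniformly as }t\to0 .
\end{equation}
A rational constant $c$ corresponds to $c\log|t|^{-1}+O(1)$.

\smallskip
{\em Step 2: the functions $\varphi^m$.} Let $mD$ be integral, and put ${\mathcal L}_m=mL+mD$ on ${\mathcal X}$. The subspaces
$${\mathcal F}^j=\{s\in H^0(X,mL):\ t^{-j}s\in H^0({\mathcal X},{\mathcal L}_m)\},\qquad j\in{\mathbb Z},$$
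form a finite decreasing filtration. Choose an adapted basis $(e_i)$, with weights $j_i$, and put
$$\varphi^m=\frac1m\max_i\big(\log|e_i|+j_i\big).$$
The norm $|\cdot|\,e^{-mf_t}$ is equivalent to a smooth Hermitian norm on ${\mathcal L}_m$. So $\varphi^m_t\le f_t+O(1)$. By \eqref{eqn:dict}, $\varphi^m\le f$, and hence $\varphi^m\le P_L(f)$.

Suppose that $s=\sum\xi_it^{-j_i}e_i$ satisfies $|s|\le e^{mf_t}$ on $X$. For small $t$, Lemma \ref{lem:norm} below gives $|\xi|\le|t|^{-1}$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eqn:Pm}
P_m(f_t)\le\varphi^m_t+\frac1m\log|t|^{-1}.
\end{equation}

\smallskip
{\em Step 3: the limit.} The explicit formula for $f_t$ shows that it satisfies the hypotheses of Theorem \ref{thm:sections} with $\lambda=C_f\log|t|^{-1}$.

Let $\varphi\le f$ be any Fubini-Study function. By \eqref{eqn:dict}, $\varphi_t\le f_t+O(1)$, so $\varphi_t\le P(f_t)+O(1)$. Theorem \ref{thm:sections} and \eqref{eqn:Pm} give
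$$\varphi_t\le\varphi^m_t+\big(CC_fm^{-\beta}+m^{-1}\big)\log|t|^{-1}+O(1).$$
Only the term $O(1)$ depends on $\varphi$. Applying \eqref{eqn:dict} again, we find $\varphi\le\varphi^m+C'm^{-\beta}$, with $C'$ independent of $\varphi$ and $m$. Taking the supremum over $\varphi$ proves the theorem over $\C$.

\smallskip
{\em Step 4: other fields.} The data $X,L,f,{\mathcal X}$ are defined over an algebraically closed subfield $k_0\subset k$ of finite transcendence degree. So are the filtrations, and we choose the $e_i$ over $k_0$. Fix an embedding $k_0\subset\C$. A given Fubini-Study function $\varphi\le f$ is defined over the algebraic closure of a finitely generated extension of $k_0$, and the embedding extends to that field. An inequality between PL functions expresses the effectivity of a divisor, so it is unaffected by extension of algebraically closed fields. Hence $\varphi\le\varphi^m+C'm^{-\beta}$, with the constants of the complex case. \QED

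\begin{lemma}\label{lem:norm}
In the notation of Step 2, for all sufficiently small $t\ne0$ and all vectors $\xi$,
$$\sup_X\Big|\sum_i\xi_it^{-j_i}e_i\Big|\,e^{-mf_t}\ge|t|\,|\xi| .$$
\end{lemma}

\pf{Lemma \ref{lem:norm}} Otherwise there are $t_l\to0$ and unit vectors $\xi^l\to\xi$ such that the sections $\sigma_l=\sum_i\xi^l_it^{-j_i}e_i$ of ${\mathcal L}_m$ are $O(|t_l|)$ on the fibre $t=t_l$. Let $\sigma$ be their limit.

Near a general point of a component $E$, choose coordinates with $t=z^b$, where $b=b_E$. Weierstrass division gives $\sigma_l=(z^b-t_l)q_l+r_l$, where $r_l$ is a polynomial in $z$ of degree less than $b$. By interpolation at the $b$ roots of $z^b=t_l$, the coefficients of $r_l$ are $O(|t_l|^{1/b})$. So $\sigma$ vanishes to order at least $b_E$ along every $E$, and $\sigma/t\in H^0({\mathcal X},{\mathcal L}_m)$.

This space is $\C^*$-invariant, so it contains each weight component of $\sigma/t$. Thus $\sum_{j_i=j}\xi_ie_i\in{\mathcal F}^{j+1}$ for all $j$. Since the basis is adapted, $\xi=0$, which is a contradiction. \QED

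\subsection{Consequences}

\subsubsection{The envelope property}
For ample $L$, continuity of envelopes is equivalent to the envelope property \cite[\S5]{BJ}. That property says that the upper semicontinuous regularization of the supremum of a bounded-above family of $L$-psh functions is $L$-psh. The psh functions for a nef class are those which are psh for all larger ample classes. So Theorem \ref{thm:na} proves the envelope conjecture for all nef classes on unibranch varieties in characteristic zero. We do not treat classes which are not nef, positive characteristic, or nontrivially valued fields.

\subsubsection{The non-Archimedean Monge-Amp\`ere equation}
It is shown in \cite[\S12]{BJ} that the envelope property implies the non-Archimedean Calabi-Yau theorem. For $(X,L)$ as in Theorem \ref{thm:na}, every probability measure of finite energy on $X^\an$ is therefore the Monge-Amp\`ere measure of an $L$-psh function of finite energy, which is unique up to a constant.

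\begin{thebibliography}{GPTW}

\bibitem[Be]{Be} R. Berman, {\em From Monge-Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).

\bibitem[BM]{BM} E. Bierstone and P. Milman, {\em Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).

\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, {\em Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, {\em Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. 25 (2016).

\bibitem[BHJ]{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, {\em Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

\bibitem[BJ]{BJ} S. Boucksom and M. Jonsson, {\em Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. 31 (2022).

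\bibitem[CC]{CC} Y.-W. L. Cho and Y.-J. Choi, {\em Continuity of solutions to complex Monge-Amp\`ere equations on compact K\"ahler spaces}, arXiv:2401.03935.

\bibitem[CGZ]{CGZ} D. Coman, V. Guedj and A. Zeriahi, {\em Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013).

\bibitem[De]{De} J.-P. Demailly, {\em Mesures de Monge-Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France 19 (1985).

\bibitem[DD+]{DD} J.-P. Demailly, S. Dinew, V. Guedj, H.H. Pham, S. Ko\l odziej and A. Zeriahi, {\em H\"older continuous solutions to Monge-Amp\`ere equations}, J. Eur. Math. Soc. 16 (2014).

\bibitem[DPa]{DPa} J.-P. Demailly and N. Pali, {\em Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. 21 (2010).

\bibitem[DP]{DP} J.-P. Demailly and M. P\u aun, {\em Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

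\bibitem[DGZ]{DGZ} S. Dinew, V. Guedj and A. Zeriahi, {\em Open problems in pluripotential theory}, arXiv:1511.00705.

\bibitem[DZ]{DZ} S. Dinew and Z. Zhang, {\em On stability and continuity of bounded solutions of degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Adv. Math. 225 (2010).

\bibitem[DV]{DV} H.-S. Do and D.-V. Vu, {\em Log continuity of solutions of complex Monge-Amp\`ere equations}, preprint.

\bibitem[EGZ]{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, {\em Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem[FN]{FN} J.E. Forn\ae ss and R. Narasimhan, {\em The Levi problem on complex spaces with singularities}, Math. Ann. 248 (1980).

\bibitem[GGZ]{GGZ} V. Guedj, H. Guenancia and A. Zeriahi, {\em Continuity of singular K\"ahler-Einstein potentials}, arXiv:2012.02018.

\bibitem[GLZ]{GLZ} V. Guedj, C.H. Lu and A. Zeriahi, {\em Stability of solutions to complex Monge-Amp\`ere flows}, Ann. Inst. Fourier 68 (2018).

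\bibitem[GKSS]{GKSS} B. Guo, S. Ko\l odziej, J. Song and J. Sturm, {\em H\"older estimates for degenerate complex Monge-Amp\`ere equations}, arXiv:2508.20933.

\bibitem[GP]{GP} B. Guo and D.H. Phong, {\em Uniform $L^\infty$ estimates: subsolutions to fully nonlinear partial differential equations}, arXiv preprint, January 2024.

\bibitem[GPT]{GPT} B. Guo, D.H. Phong and F. Tong, {\em On $L^\infty$ estimates for complex Monge-Amp\`ere equations}, Ann. of Math. 198 (2023).

\bibitem[GPTW]{GPTW} B. Guo, D.H. Phong, F. Tong and C. Wang, {\em On the modulus of continuity of solutions to complex Monge-Amp\`ere equations}, arXiv preprint, 2021.

\bibitem[GSS]{GSS} B. Guo, J. Song and J. Sturm, {\em Geometric H\"older estimates for complex Monge-Amp\`ere equations}, arXiv:2609.28982; {\em Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem[Iz]{Iz} S. Izumi, {\em A measure of integrity for local analytic algebras}, Publ. RIMS 21 (1985).

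\bibitem[K]{K} S. Ko\l odziej, {\em The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).

\bibitem[LTZ]{LTZ} M.-C. Lee, V. Tosatti and J. Zhang, {\em Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, arXiv:2602.19913.

\bibitem[Oh]{Oh} T. Ohsawa, {\em On the extension of $L^2$ holomorphic functions II}, Publ. RIMS 24 (1988).

\end{thebibliography}

\end{document}
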